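\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{\bf Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bj}{\boldsymbol{j}}
\newcommand{\bc}{\boldsymbol{c}}

\title{\bf The Memory Needed for Statistical Inference in High-dimensional Regression with Streaming Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Online inference for regression models usually relies on a stored $p\times p$ information matrix. We determine when a summary of this size is needed. Consider one coefficient of a Gaussian linear model with an unknown, well-conditioned design covariance, and a procedure that reads $N$ observations once and keeps $B$ bits. For $p\log^3p\le B\le p^2/\log^3p$, we show that confidence intervals of length $O(N^{-1/2})$ exist if and only if $N\gtrsim p\log(p^2/B)$. Below this threshold the loss is in the rate. When $N$ is a constant multiple of $p$, least squares gives length $N^{-1/2}$, whereas no procedure with $o(p^2)$ bits attains any polynomial rate. With at most $p^{2-\gamma}$ bits the optimal length is $N^{-\Theta(1/\log\log N)}$. The lower bound also holds for probit and logistic regression. Its proof shows that the power function of a small-memory test against a random covariance spike is close to a polynomial of low degree. The threshold is attained by stochastic gradient descent with a new sketched error correction, which is asymptotically efficient when $N\gg p\log(p^2/B)$.
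\end{abstract}

\noindent{\it Keywords:} Confidence interval, high-dimensional data, memory lower bound, moment matching, online error correction.

\section{Introduction}
When data arrive as a stream and cannot be revisited, every later conclusion must be drawn from a summary of the past. In a regression with $p$ covariates the natural summary contains the information matrix, which has about $p^2/2$ entries. For large $p$ this matrix dominates the storage. It is therefore important to know whether it is essential for inference or only convenient.

Many online methods keep it. Examples are the updated estimating equations of Schifano et al.\ (2016), the renewable estimator of Luo and Song (2020), and the online debiased lasso of Luo et al.\ (2021) for sparse generalized linear models (GLMs). Gao et al.\ (2026) removed the restriction on the number of batches from the estimation theory of the last method, again storing the matrix. Luo et al.\ (2021) ask which summary statistics online debiasing requires and whether it can match its offline counterpart. They also suggest a low-rank compression of the matrix and leave its analysis open.

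Methods based on stochastic gradient descent (SGD) keep only a few vectors. Averaged SGD is efficient in fixed dimension (Polyak and Juditsky, 1992) and yields confidence intervals (Chen et al., 2020). Han et al.\ (2024) gave a debiased version for sparse models. For least squares, averaged SGD attains the optimal order $p/N$ of the excess risk (Bach and Moulines, 2013), so the matrix is not needed for the rate of estimation. For inference on a linear functional without sparsity, Agrawalla et al.\ (2025) proved a central limit theorem when $N\gtrsim p^{1+\delta}$. Offline least squares needs only $N\ge 2p$ for root-$N$ intervals. These results leave open whether some other small summary can do the same.

Known memory lower bounds do not settle this. Those of Steinhardt and Duchi (2015) for sparse regression concern memory below $p$. Following Raz (2018), quadratic bounds were proved for regression on worst-case streams (Dagan et al., 2019), and for recovering the whole coefficient vector to high precision from nearly or exactly noiseless Gaussian data (Sharan et al., 2019; OpenAI, 2026). Dudeja and Hsu (2024) and Pensia et al.\ (2026) obtained superlinear bounds for tensor and non-Gaussian component problems. We know of no superlinear bound for a single coefficient in a well-conditioned regression with constant noise.

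We address three questions: (i) can a summary much smaller than the information matrix support root-$N$ inference whenever the full data can? (ii) if not, how much accuracy is lost? and (iii) how many observations make up for a given memory? All three answers depend on the ratio
\[
\rho=\frac{p\log(p^2/B)}{N}.
\]
Our contributions are as follows. First, when $\rho$ exceeds a constant, every $B$-bit procedure needs intervals of length at least $p^{-C/\log\rho}$ in linear, probit and logistic regression. Second, when $\rho$ is below a constant, we construct a root-$N$ procedure for the linear model, which is efficient as $\rho\to0$. Third, for $B\le p^{2-\gamma}$, mini-batch SGD attains the lower bound up to the constant in the exponent.

The lower bound draws on several earlier ideas. Priors with matching moments are a classical tool for functional estimation (Lepski et al., 1999; Cai and Low, 2011). Verzelen and Gassiat (2018) used them for an unknown design covariance when $p$ is much larger than $N$. Kong and Valiant (2017) estimate spectral moments by sums over cycles of observations. Chiplunkar et al.\ (2022) showed for graph streams that small memory can follow a cycle only if its edges arrive in a favorable order. Building a hard distribution from many small steps is in the spirit of Raz and Tal (2019). Our main new tool is Theorem~\ref{thm:poly}, which makes moment matching effective against memory-limited procedures at sample sizes where the offline problem is easy.

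Section~\ref{sec:method} defines online procedures and presents our estimator. Section~\ref{sec:asym} states the lower and upper bounds, and Section~\ref{sec:disc} discusses what remains open. The proofs are in the Appendix.

\subsection{Notation}
We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_q$ for the $L^q$ norm of a random variable, and $e_1$ for the first unit vector. The transpose $A^\top$ never includes conjugation. For a vector $\bj$ of nonnegative integers, $|\bj|=\sum_tj_t$ and $\bj!=\prod_tj_t!$. We put $[x]_j=x(x+2)\cdots(x+2j-2)$. The positive constants $c,C$ may change from line to line. They are universal in the lower bound and may depend on the conditioning constant $\kappa$ in the upper bounds. Throughout, $p$ is sufficiently large.

\section{Methodology}\label{sec:method}
Independent and identically distributed observations $(x_i,y_i)\in\mathbb R^p\times\mathbb R$ arrive in batches $\mD_1,\dots,\mD_b$ of fixed sizes $n_1,\dots,n_b$. Let $N=\sum_jn_j$ and $n_{\max}=\max_jn_j$. A \emph{$B$-bit online procedure} starts from a fixed state $M_0$ and computes
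\[
M_j=\varphi_j(M_{j-1},\mD_j,\omega)\in\{0,1\}^B .
\]
Its output is a function of $(M_{b-1},\mD_b,\omega)$. The maps are arbitrary measurable functions and $\omega$ is a random seed independent of the data. Only the summary carried between batches is charged.

The target is the first coordinate of the regression coefficient $\beta^0$. For a given model, let $\ell^*=\ell^*(N,p,B)$ be the infimum of all $\ell$ for which some $B$-bit procedure returns an interval that, under every distribution in the model, has length at most $\ell$ and contains $\beta_1^0$ with probability at least $0.9$. By Markov's inequality, a uniformly valid $95\%$ interval has worst-case expected length at least $\ell^*/20$.

The rest of this section concerns the linear model $y=x^\top\beta^0+\epsilon$, where $x\sim N(0,\Sigma)$ and $I\preceq\Sigma\preceq\kappa I$. An integer $1\le r\le p$ controls the memory.

\subsection{Online initial estimator}
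We cut the stream into mini-batches $(X_t,Y_t)$ of size $m$ and iterate
\begin{equation}\label{eq:sgd}
\beta^{(t)}=\beta^{(t-1)}+\frac{\eta}{m}X_t^\top\big(Y_t-X_t\beta^{(t-1)}\big),\qquad\eta=1/\kappa .
\end{equation}
The gradient is accumulated one observation at a time, so the mini-batches need not agree with the batches $\mD_j$.

The first stage starts at zero and makes $T_1=\lceil2\kappa\log(4p/r)\rceil$ steps with $m=m_1=\lceil C_\kappa p\rceil$, for a large constant $C_\kappa$. With $\widehat\Sigma_t=X_t^\top X_t/m$, its last iterate satisfies
\begin{equation}\label{eq:R}
\widetilde\beta=(I-R)\beta^0+\nu,\qquad R=(I-\eta\widehat\Sigma_{T_1})\cdots(I-\eta\widehat\Sigma_1),
\end{equation}
where $\nu$ has mean zero given the covariates. The bias $R\beta^0$ has norm of order at most $r/p$. This is harmless for estimation, but it can be far larger than $N^{-1/2}$.

\subsection{Online error correction}
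By \eqref{eq:R}, the vector $\sum_{k\ge0}R^k\widetilde\beta$ is unbiased. We cannot store $R$. However, for a fixed $p\times r$ matrix $V$ we can compute $RV$ online, by running \eqref{eq:sgd} from the columns of $V$ with all responses set to zero.

Let $K=\lceil\log_2p\rceil$ and draw independent count-sketch matrices $V_1,\dots,V_K$ (Charikar et al., 2004) as follows. Partition the $p$ coordinates uniformly at random into $r$ groups whose sizes differ by at most one. Row $i$ has an independent random sign in the column of its group and zeros elsewhere. Then $\E V_kV_k^\top=I$. At the end of the first stage put
\begin{equation}\label{eq:corr}
v_0=\widetilde\beta,\qquad v_k=(RV_k)V_k^\top v_{k-1},\qquad\check\beta=\sum_{k=0}^Kv_k .
\end{equation}
Every term uses the same $R$, and only the sketches are independent. The correction therefore needs no new observations.

\subsection{Averaging and variance estimation}
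The second stage restarts \eqref{eq:sgd} at $\beta^{(0)}=\check\beta$. It uses $m=m_2=\lceil p(N/p)^{1/3}\rceil$ and makes $T_2=\lfloor(N-T_1m_1)/m_2\rfloor$ steps. Our estimator is
\begin{equation}\label{eq:avg}
\widehat\beta=\frac1{T_2}\sum_{t=0}^{T_2-1}\beta^{(t)} .
\end{equation}
For a unit contrast $a$, such as $e_1$, we also run $w^{(t)}=w^{(t-1)}+\eta(a-\widehat\Sigma_tw^{(t-1)})$ from $w^{(0)}=0$ in this stage. Let $\widehat\sigma^2$ be the mean squared residual of $\beta^{(T_2-1)}$ on the last mini-batch, and let $\widehat s^{\,2}=\widehat\sigma^2a^\top w^{(T_2)}$.

\subsection{Algorithm}
Algorithm~\ref{alg} collects these steps.
\begin{algorithm}[h]
\caption{Sketch-corrected online inference}\label{alg}
\begin{algorithmic}[1]
\State Draw $V_1,\dots,V_K$; set $U_k=V_k$ and $\beta^{(0)}=0$.
\For{$t=1,\dots,T_1$}
\State Update $\beta^{(t)}$ by \eqref{eq:sgd}; replace each $U_k$ by $U_k-\eta\widehat\Sigma_tU_k$.
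\EndFor
\State Compute $\check\beta$ by \eqref{eq:corr}, using $RV_k=U_k$; restart at $\check\beta$.
\For{$t=1,\dots,T_2$}
\State Update $\beta^{(t)}$, $w^{(t)}$ and the running sum in \eqref{eq:avg}.
\EndFor
\State \Return $\widehat\beta$ and the interval $a^\top\widehat\beta\pm1.96\,\widehat s/\sqrt N$.
\end{algorithmic}
\end{algorithm}

\begin{remark}
The matrices $\widehat\Sigma_t$ are never formed. The algorithm stores $O(rp\log p)$ numbers during the first stage and $O(p)$ numbers afterwards.
\end{remark}

\section{Asymptotic properties}\label{sec:asym}
We first give the lower bound, then two upper bounds, and then their consequences.

\begin{assumption}\label{ass}
Fix $\kappa\ge3$. The unknown parameters satisfy $I\preceq\Sigma\preceq\kappa I$ and $\|\beta^0\|\le\kappa$, and one of the following models holds.

(A1) Linear: $x\sim N(0,\Sigma)$ and $y\mid x\sim N(x^\top\beta^0,\sigma^2)$, with unknown $\sigma\in[1/\kappa,\kappa]$.

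(A2) Probit: $x\sim N(0,\Sigma)$ and $P(y=1\mid x)=\Phi(x^\top\beta^0)$.

(A3) Logistic: $y$ is uniform on $\{0,1\}$ and $x\mid y\sim N\{(y-1/2)\Sigma\beta^0,\Sigma\}$, so that the log odds of $y=1$ given $x$ are $x^\top\beta^0$.
\end{assumption}
A lower bound for these models also holds for every larger class of designs.

\begin{theorem}\label{thm:lower}
There are universal constants $C_0,C_1$ with the following property. Suppose that $N\ge p$, $p\le B\le p^2$ and
\[
\rho:=\min\Big\{\frac{p\log(p^2/B)}{N},\ \frac{p}{n_{\max}}\Big\}\ge C_0 .
\]
Then, in each of the models (A1)--(A3),
\[
\ell^*(N,p,B)\ge p^{-C_1/\log\rho}.
\]
In (A1) the same bound holds for intervals for $\sigma^2$.
\end{theorem}

\begin{remark}
Some condition on $n_{\max}$ is necessary, since a single batch of size $2p$ already gives the offline rate in (A1). If $n_{\max}\le N/\log p$, and in particular if observations arrive singly, then $\rho=p\log(p^2/B)/N$.
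\end{remark}

\begin{theorem}\label{thm:upper}
Assume (A1) and $Cp\log(4p/r)\le N\le p^2$. For any batch sizes, Algorithm~\ref{alg} can be run with $Crp\log^2p$ bits. There is an event $\mathcal E$ of probability $1-o(1)$ such that, for every unit vector $a$,
\[
a^\top(\widehat\beta-\beta^0)=\frac1{T_2m_2}\sum_ia^\top\Sigma^{-1}x_i\epsilon_i+E_a,\qquad
\E(E_a^21_{\mathcal E})\le\frac CN\Big(\frac pN\Big)^{1/3}.
\]
The sum runs over the $T_2m_2\ge N/4$ observations of the second stage. If $N/\{p\log(4p/r)\}\to\infty$, then, uniformly over the model,
\[
\frac{\widehat s^{\,2}}{\sigma^2a^\top\Sigma^{-1}a}\to_p1,\qquad
\frac{\sqrt N\,a^\top(\widehat\beta-\beta^0)}{\widehat s}\to_dN(0,1).
\]
\end{theorem}
The limiting variance is that of offline least squares. With fewer observations, the plain iteration \eqref{eq:sgd} gives the following rate.

\begin{theorem}\label{thm:sgd}
Assume (A1), $p\le N\le p^2$ and $B\ge Cp\log p$. Let $\rho_0=p\log p/N$. Then $\ell^*\le Cp^{-c/\log(2+\rho_0)}$.
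\end{theorem}

\begin{corollary}\label{cor:threshold}
Assume (A1), $p\le N\le p^2$, $n_{\max}\le N/\log p$ and $p\log^3p\le B\le p^2/\log^3p$.
\begin{enumerate}
\item[(i)] If $N\ge Cp\log(p^2/B)$, then $\ell^*\asymp N^{-1/2}$. If $\rho\to0$, efficient inference is possible.
\item[(ii)] If $N\le cp\log(p^2/B)$, then $\ell^*\ge N^{-1/4}$.
\item[(iii)] If, in addition to (ii), $B\le p^{2-\gamma}$ for a fixed $\gamma>0$, then
\[
p^{-C_1/\log\rho}\le\ell^*\le p^{-c_\gamma/\log\rho}.
\]
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:prop}
Let $N\ge2p$ and $N=O(p)$. If $B=o(p^2)$ and $n_{\max}=o(p)$, then $\ell^*\ge N^{-o(1)}$ in each of (A1)--(A3). In model (A1) with $n_{\max}\le N/\log p$,
\[
\ell^*=\begin{cases}
N^{-\Theta(1/\log\log N)},& Cp\log p\le B\le p^{2-\gamma},\\
\Theta(N^{-1/2}),& B\ge Cp^2\log p .
\end{cases}
\]
\end{corollary}
Thus, in the proportional regime, no compression of the information matrix to $o(p^2)$ bits preserves a polynomial rate, even for one coefficient named in advance.

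The key to Theorem~\ref{thm:lower} is the next result. A \emph{$(T,m,B)$-test} reads $m\times p$ matrices $X_1,\dots,X_T$ in order, updates $M_t=\varphi_t(M_{t-1},X_t)\in\{0,1\}^B$, and returns $F=F(M_T)\in\{0,1\}$. Let $u$ be uniform on the unit sphere. Define the power function $g(\lambda)$ as the probability that $F=1$ when, given $u$, all rows are independent $N(0,I+\lambda uu^\top)$.

\begin{theorem}\label{thm:poly}
There are universal constants $c_0,C_2$ with the following property. Let $p\le B\le p^2$, $1\le T\le c_0\log(p^2/B)$ and $p/T\le m\le p$. For every $(T,m,B)$-test there is a polynomial $\widetilde g(\lambda)=\sum_Jg_J\lambda^J$ such that
\[
\sup_{0\le\lambda\le2^{-20}}|g(\lambda)-\widetilde g(\lambda)|\le e^{-\sqrt p},\qquad
|g_J|\le C_2^{T+J}(m/p)^{J/4}.
\]
\end{theorem}

\begin{remark}
The coefficients decay according to the size $m$ of one block, although the test sees $Tm$ observations. The reason is as follows. The likelihood ratio expands into products of traces such as $\tr(S_{t_1}\cdots S_{t_q})$, where $S_t$ is built from block $t$. Few sequences $(t_1,\dots,t_q)$ move slowly in time. Every other sequence crosses some time point often, and each crossing costs a power of $B/p^2$.
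\end{remark}

\section{Discussion}\label{sec:disc}
We have shown that a $p\times p$ summary is needed for root-$N$ inference on one regression coefficient when $N$ is proportional to $p$. With $B$ bits, root-$N$ inference becomes possible at a sample size of order $p\log(p^2/B)$. Since the excess risk has optimal order under linear memory, this cost is specific to inference.

Several questions remain. First, the hard coefficient vectors are dense, so our results do not conflict with small-memory methods under strong sparsity, such as that of Han et al.\ (2024). They show that such methods must exploit sparsity or have more data. Second, our matching procedures are for the linear model. For probit and logistic regression we prove only the lower bound. Third, we have not determined the constants in the threshold and the exponent, their dependence on $\kappa$, or the effect of several passes.

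\section*{Appendix}
We prove Theorem~\ref{thm:lower} from Theorem~\ref{thm:poly}, then Theorem~\ref{thm:poly}, and then the upper bounds and the corollaries. Four lemmas are proved at the end. We use the following standard facts (Janson, 1997; Davidson and Szarek, 2001).

(F1) An $L$-Lipschitz function $f$ of a standard Gaussian vector satisfies $P(|f-\E f|>x)\le2e^{-x^2/(2L^2)}$. For an $m\times p$ standard Gaussian matrix, the largest singular value exceeds $\sqrt m+\sqrt p+x$ with probability at most $e^{-x^2/2}$. If $m\ge p$, the same bound holds for the event that the smallest is below $\sqrt m-\sqrt p-x$.

(F2) A complex-valued polynomial $f$ of degree at most $2D$ in Gaussian variables satisfies $\|f\|_q\le(q-1)^D\|f\|_2$ for $q\ge2$. The same holds for an even polynomial in a uniform unit vector $u$. To see this, make $f$ homogeneous and write a standard Gaussian vector as $G=\|G\|u$.

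(F3) If $f$ is homogeneous of degree $2J$, then $\E f(u)=\omega_Jp^{-J}\E f(G)$, where $\omega_J=p^J/[p]_J\le1$.

(F4) For perfect matchings $\fm,\fm'$ of $2j$ points, let $\cyc(\fm,\fm')$ be the number of cycles in their union. By induction on $j$, $\sum_{\fm'}x^{\cyc(\fm,\fm')}=[x]_j$.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
\textbf{Step 1: reduction to a precision entry.}
Let $w\sim N(0,\Gamma)$ with $I\preceq\Gamma\preceq2I$, and put $\theta=(\Gamma^{-1})_{11}\in[1/2,1]$. We turn $w$ into an observation from each model without knowing $\Gamma$.

For (A1), take $y=w_1$ and $x=w+\zeta e_1$, where $\zeta\sim N(0,1)$ is independent of $w$. Then $\Sigma=\Gamma+e_1e_1^\top$ and $\|\beta^0\|^2\le\operatorname{Var}(y)\le2$. The conditional variance of $w_1$ given its other coordinates is $1/\theta$, and hence $\beta_1^0=\sigma^2=1/(1+\theta)$.

For (A2), take the same $x$ and $y=1\{w_1>0\}$. This divides the coefficient vector by $\sigma$, so $\beta_1^0=(1+\theta)^{-1/2}$ and $\|\beta^0\|\le2$.

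For (A3), draw $y$ uniformly and take $x=w+(y-1/2)e_1$. Then $\beta^0=\Gamma^{-1}e_1$ and $\beta_1^0=\theta$.

In each case $\beta_1^0$ is a monotone function of $\theta$ whose derivative is at least $1/6$ in absolute value. An interval of length $\ell$ therefore gives a $B$-bit estimator $\widehat\theta$ with $P(|\widehat\theta-\theta|\le3\ell)\ge0.9$.

\textbf{Step 2: blocks.}
Take $T=\lfloor c_1\log(p^2/B)\rfloor$, with $c_1\le c_0$ so small that $C_2^T\le p$. Since $\log(p^2/B)\ge\rho\ge C_0$, we have $T\ge c_1\log(p^2/B)/2$ for large $C_0$. Assign a batch to block $t$ if the index of its first observation lies in $((t-1)N/T,tN/T]$. Each block then has at most $m=\lceil N/T\rceil+n_{\max}$ observations. We pad it to exactly $m$ with observations that are ignored. For large $C_0$,
\[
p/T\le m\le(2/c_1+2)p/\rho\le p/\sqrt\rho .
\]
Once all auxiliary randomness is fixed, any decision based on $\widehat\theta$ is a $(T,m,B)$-test.

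\textbf{Step 3: two priors.}
Let $\lambda_*=\min\{2^{-20},1/(2C_2)\}$, $k=\lceil24\log p/\log\rho\rceil$ and $h=\lambda_*/k$. Let $\mu_+$ give mass $2^{1-k}\binom ki$ to $ih$ for even $i\in\{0,\dots,k\}$, and define $\mu_-$ likewise for odd $i$. These probability measures have the same moments of order less than $k$. The numbers $a_\pm=\int\lambda/(1+\lambda)\,d\mu_\pm$ satisfy
\[
|a_+-a_-|=\frac{2^{1-k}k!\,h^k}{\prod_{i=0}^k(1+ih)}\ge2(\lambda_*/6)^k .
\]
Call $H=O\operatorname{diag}(\sqrt{1+\lambda},1,\dots,1)O'$ a factor of type $\pm$ if $\lambda\sim\mu_\pm$ and $O,O'$ are Haar orthogonal matrices, all independent. The prior $\pi_\pm$ is the law of $\Gamma=AA^\top$, where $A=H_1\cdots H_p$ is a product of independent factors of type $\pm$.

For a fixed unit vector $v$, we have $\|Hv\|^2=1+\lambda\xi$ and $\|H^{-1}v\|^2=1-\xi'\lambda/(1+\lambda)$. Each of $\xi,\xi'$ is independent of $\lambda$ and distributed as $u_1^2$. These laws do not depend on $v$, so successive factors multiply the squared norm by independent amounts.

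Clearly $\Gamma\succeq I$. Jensen's inequality gives $\E e^{p\xi/4}\le\E e^{G_1^2/4}=\sqrt2$, and hence
\[
P(\|Av\|^2>e^{16\lambda_*})\le2^{p/2}e^{-4p}.
\]
A union bound over a $1/8$-net of size $17^p$ shows that $\|\Gamma\|\le(8/7)^2e^{16\lambda_*}\le2$ with probability at least $1-e^{-p/2}$.

Also, $\theta=\|A^{-1}e_1\|^2$ is a product of $p$ independent variables in $[0,1]$. Its mean is $\theta_\pm=(1-a_\pm/p)^p$ and its variance is at most $p\E\xi^2\le3/p$. Since $\rho\le\log p$, we have $k\le25\log p/\log\rho$. Thus, for large $C_0$,
\begin{equation}\label{eq:gap}
\Delta:=|\theta_+-\theta_-|\ge(\lambda_*/6)^k\ge p^{-C/\log\rho}\ge p^{-1/4}.
\end{equation}
By Chebyshev's inequality, $|\theta-\theta_\pm|\le\Delta/8$ with $\pi_\pm$-probability $1-o(1)$.

\textbf{Step 4: no test separates the priors.}
The law of a factor is invariant under orthogonal multiplication on either side. By the singular value decomposition, any random matrix with this invariance has the same law as its transpose. A product of independent such matrices is again invariant. For two independent factors it follows that
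\[
HH'\overset d=(HH')^\top=H'^\top H^\top\overset d=H'H .
\]
So the law of $A$ depends only on the number of factors of each type.

Pass from $\pi_-$ to $\pi_+$ in $p$ steps, changing the type of one factor at each step. We may place that factor last. Then $\Gamma=P(I+\lambda uu^\top)P^\top$, where $P$, $\lambda$ and $u$ are independent and only the law of $\lambda$ changes. Given $P$, multiplying each observation by $P$ and then applying a $(T,m,B)$-test is again such a test. By Theorem~\ref{thm:poly}, its power function satisfies
\[
\Big|\int g\,d(\mu_+-\mu_-)\Big|\le2e^{-\sqrt p}+\sum_{J\ge k}C_2^T(C_2\lambda_*)^J\rho^{-J/8}\le2e^{-\sqrt p}+2p^{-2}.
\]
Summing over the $p$ steps, the acceptance probabilities of any test under $\pi_+$ and $\pi_-$ differ by $o(1)$. The bound is uniform over tests, so we may average over the auxiliary randomness.

If $\ell\le\Delta/12$, the test that chooses the point of $\{\theta_+,\theta_-\}$ nearer to $\widehat\theta$ is correct with probability $0.9-o(1)$ under both priors. This is a contradiction. Hence $\ell^*\ge\Delta/12$, and the factor $12$ is absorbed into the exponent in \eqref{eq:gap}. The statement for $\sigma^2$ follows because $\sigma^2=\beta_1^0$ in Step 1.
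\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
All expectations below are under the null law, in which the $X_t$ are standard Gaussian matrices. Let $X_t'$ be independent copies and put
\[
Z_t=(X_t+\mathrm iX_t')/\sqrt2,\qquad S_t=Z_t^\top Z_t .
\]
For $0\le\lambda<1$, a Gaussian integral shows that the likelihood ratio of block $t$ is
\begin{align*}
L_t(u)&=(1+\lambda)^{-m/2}\exp\Big\{\frac{\lambda\|X_tu\|^2}{2(1+\lambda)}\Big\}
=\E\{e^{\lambda u^\top S_tu}\mid X_t\}=\sum_{j\ge0}\lambda^jL_{t,j}(u),\\
L_{t,j}(u)&=\E\{(u^\top S_tu)^j\mid X_t\}/j! .
\end{align*}
The series converges absolutely in $L^1$, because $\E e^{\lambda|u^\top S_tu|}\le\E e^{\lambda\|Z_tu\|^2}<\infty$. Set
\[
D_0=\lceil\sqrt B\rceil,\qquad D_t=2^tD_0,\qquad\delta=2^{T+1}D_0/p .
\]
The condition on $T$ gives $\delta^{1/T}\le8e^{-1/(2c_0)}$, which is as small as we wish. In particular $\delta\le2^{-T}\le m/p$. Define the polynomial
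\[
\widetilde g(\lambda)=\E\Big\{F\prod_{t=1}^T\sum_{j\le D_t}\lambda^jL_{t,j}(u)\Big\},
\]
where $u$ is independent of the data. Its degree is at most $\sum_tD_t\le\delta p\le m$.

The effect of the memory constraint enters through the first lemma.

\begin{lemma}\label{lem:replica}
Let $m,s\le p\le B$, and let $M$ be a function of $Z=(Z_1,\dots,Z_s)$ with at most $2^B$ values. Let $\widetilde Z$ be a conditionally independent copy of $Z$ given $M$, and let $S_t^\dagger$ be the complex conjugate of $\widetilde Z_t^\top\widetilde Z_t$. There is an event $\mathcal G$ of probability at least $1-e^{-p}$ on which, for all $q\ge1$, every product $W$ of $q$ matrices from $\{S_t,S_t^\dagger:t\le s\}$ satisfies
\[
|\tr W|\le\sqrt B\,(256p)^q .
\]
\end{lemma}

\begin{lemma}\label{lem:block}
If $M$ is a function of $X_t$ with at most $2^B$ values, then for all $j\ge0$,
\[
\E\big[\E\{L_{t,j}(u)\mid M,u\}^2\big]\le4^{D_0}2^{22j}.
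\]
\end{lemma}

\textbf{Step 1: the truncation error.}
Given $M_1,\dots,M_T$, the blocks are independent, and the law of $X_t$ depends only on $(M_{t-1},M_t)$. Let $f_t(u)$ and $h_t(u)$ be the conditional expectations, given these two states, of $L_t(u)$ and of $\sum_{j\le D_t}\lambda^jL_{t,j}(u)$. Then
\[
g=\E\Big(F\prod_tf_t\Big),\qquad\widetilde g=\E\Big(F\prod_th_t\Big).
\]
Each $f_t$ is nonnegative and has mean one given $u$ and the earlier states. Telescoping and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:tele}
|g-\widetilde g|\le\sum_{t=1}^T\E|h_1\cdots h_{t-1}(f_t-h_t)|\le\sum_{t=1}^T\|h_1\cdots h_{t-1}\|_2\|f_t-h_t\|_2 .
\end{equation}
Write $\|\cdot\|_{q,u}$ for the norm over $u$ alone. Apply Lemma~\ref{lem:block} conditionally on the earlier states and use Minkowski's inequality. For $\lambda\le2^{-20}$ we obtain
\[
\E(\|h_t\|_{2,u}^2\mid M_1,\dots,M_{t-1})\le16^{D_0},\qquad\|f_t-h_t\|_2\le2^{D_0-9D_t}.
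\]
For fixed states, $h_s$ is an even polynomial in $u$ of degree at most $2D_s$. H\"older's inequality with exponents $2^{t-s+1}$ and (F2) give
\[
\|h_1\cdots h_{t-1}\|_{2,u}\le\prod_{s<t}2^{(t-s+1)D_s}\|h_s\|_{2,u}\le8^{D_t}\prod_{s<t}\|h_s\|_{2,u},
\]
since $\sum_{i\ge1}(i+1)2^{-i}=3$. Taking conditional expectations successively, we get $\|h_1\cdots h_{t-1}\|_2\le8^{D_t}4^{(t-1)D_0}$. As $2tD_0\le D_t$, the $t$th term of \eqref{eq:tele} is at most $2^{-5D_t}$. The sum is at most $e^{-D_0}\le e^{-\sqrt p}$.

\textbf{Step 2: expansion in matchings.}
Fix $\bj=(j_1,\dots,j_T)$ with $|\bj|=J$. Take $j_t$ labelled \emph{boxes} of time $t$. Each box stands for $S_t$ and has two \emph{legs}, which stand for its two indices. For a perfect matching $\fm$ of the $2J$ legs, let $P_\fm$ be the scalar obtained by contracting the indices in each pair. The boxes and pairs form cycles, and $P_\fm$ is the product of the corresponding traces. Wick's formula reads
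\[
\E_G\prod_t(G^\top S_tG)^{j_t}=\sum_\fm P_\fm .
\]
For $1\le s<T$, let $c_s$ be the number of pairs that join a time at most $s$ to a later time. We call $\bc=(c_1,\dots,c_{T-1})$ the crossing vector of $\fm$. Note that $|\bc|$ is the sum of the time differences over all pairs. Put
\[
Q_{\bj,\bc}=\frac1{p^J\bj!}\sum_{\fm\text{ with crossing vector }\bc}P_\fm .
\]
Since $F$ does not depend on the $X_t'$, (F3) gives
\begin{equation}\label{eq:gJ}
g_J=\omega_J\sum_{|\bj|=J,\ j_t\le D_t}\ \sum_{\bc}\E(FQ_{\bj,\bc}).
\end{equation}
We bound each term in two ways. The first ignores the memory constraint, and the second uses it at a single time.

\begin{lemma}\label{lem:offline}
At most $\bj!\,8^J2^{T+|\bc|}$ matchings have crossing vector $\bc$. If $J\le m\le p$, then $\|Q_{\bj,\bc}\|_2^2\le2^{T+|\bc|}(144m/p)^J$.
\end{lemma}

\begin{lemma}\label{lem:cut}
Suppose that $\max(J,\sqrt B)\le\delta p\le m\le p$. For every $1\le s<T$,
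\[
|\E(FQ_{\bj,\bc})|\le C^{T+J+|\bc|}\delta^{c_s/4}.
\]
\end{lemma}

\textbf{Step 3: summation.}
If $\bc\ne0$, choose $s$ with $c_s\ge|\bc|/T$ and take the geometric mean of the two bounds. This gives
\[
|\E(FQ_{\bj,\bc})|\le C^{T+J}(m/p)^{J/4}\big(C\delta^{1/(8T)}\big)^{|\bc|},
\]
which also holds for $\bc=0$ by Lemma~\ref{lem:offline}. The constant $C$ does not depend on $c_0$, so we may choose $c_0$ such that $C\delta^{1/(8T)}\le1/2$. The sum of the last factor over $\bc$ is then at most $2^T$. There are at most $2^{T+J}$ vectors $\bj$, and \eqref{eq:gJ} gives the bound on $g_J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
We work in exact arithmetic until the last step.

\textbf{Step 1: the corrected estimator.}
By (F1), for large $C_\kappa$ the event $\mathcal E_1$ that $\|\widehat\Sigma_t-\Sigma\|\le1/2$ for all $t\le T_1$ has probability $1-o(1)$. Condition on first-stage covariates in $\mathcal E_1$. Then $\|I-\eta\widehat\Sigma_t\|\le1-1/(2\kappa)$, so $\|R\|\le r/(4p)$. The vector $\nu$ in \eqref{eq:R} is a sum of independent centered terms with geometrically decreasing covariances. Hence $\operatorname{Cov}(\nu)\preceq(C/p)I$ and $\E\|v_0\|^2\le C$.

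Let $\Pi_k=V_kV_k^\top$. Then $\|\Pi_k\|\le2p/r$, and so $\|v_k\|\le2^{-k}\|v_0\|$. Two given coordinates share a group with probability at most $1/r$. For fixed vectors $z$ and $v$ it follows that
\[
\E\{z^\top(\Pi_k-I)v\}^2\le2\|z\|^2\|v\|^2/r .
\]
From \eqref{eq:R} and \eqref{eq:corr},
\[
(I-R)(\check\beta-\beta^0)=\nu-Rv_K+R\sum_{k=1}^K(\Pi_k-I)v_{k-1}.
\]
The terms of the last sum are martingale differences. Since $\|(I-R)^{-1}\|\le4/3$, $2^{-K}\le1/p$ and $\|R\|^2/r\le1/p$, we obtain
\begin{equation}\label{eq:iso}
\E\{a^\top(\check\beta-\beta^0)\}^2\le C/p\quad\text{for every unit vector }a.
\end{equation}
In particular $\E\|\check\beta-\beta^0\|^2\le C$.

\textbf{Step 2: the recursion.}
For the iteration \eqref{eq:sgd}, let $d_t=\beta^{(t)}-\beta^0$. Then
\[
d_t=(I-\eta\Sigma)d_{t-1}+\eta\xi_t,\qquad\xi_t=\frac1m\sum_{i\in\text{mini-batch }t}x_i\epsilon_i-(\widehat\Sigma_t-\Sigma)d_{t-1}.
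\]
The $\xi_t$ are martingale differences with conditional covariance at most $C(1+\|d_{t-1}\|^2)I/m$. With $\varrho=1-1/\kappa$, this gives
\begin{align}
\E\|d_t\|^2&\le\varrho^2\E\|d_{t-1}\|^2+C(p/m)(1+\E\|d_{t-1}\|^2),\label{eq:rec1}\\
\E(a^\top d_t)^2&\le\E\{a^\top(I-\eta\Sigma)^td_0\}^2+(C/m)\max_{i<t}(1+\E\|d_i\|^2).\label{eq:rec2}
\end{align}

\textbf{Step 3: averaging.}
Let $\alpha=N/p$, which exceeds a large constant. In the second stage $p/m_2\le\alpha^{-1/3}$, $T_2\asymp\alpha^{2/3}$ and $T_2m_2\ge N/4$. By \eqref{eq:rec1}, $\E\|d_t\|^2\le Ce^{-ct}+C\alpha^{-1/3}$. By \eqref{eq:iso} and \eqref{eq:rec2}, $\E(a^\top d_t)^2\le C/p$ for all $t$ and all unit $a$. Summing the recursion, as in Polyak and Juditsky (1992), yields
\[
\widehat\beta-\beta^0=\frac{\Sigma^{-1}}{T_2m_2}\sum_ix_i\epsilon_i
+\frac{\Sigma^{-1}(d_0-d_{T_2})}{\eta T_2}
-\frac{\Sigma^{-1}}{T_2}\sum_{t=1}^{T_2}(\widehat\Sigma_t-\Sigma)d_{t-1}.
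\]
In the direction $a$, the second term has second moment at most $C/(pT_2^2)\le C\alpha^{-1/3}/N$. The third is a sum of martingale differences, with second moment at most
\[
\frac C{T_2^2m_2}\sum_t\E\|d_{t-1}\|^2\le\frac{C\alpha^{-1/3}}N .
\]
This proves the expansion.

If $N/\{p\log(4p/r)\}\to\infty$, then $\alpha\to\infty$ and $T_2m_2/N\to1$. Lyapunov's theorem applies uniformly to the first term. Given the past, $\widehat\sigma^2$ is distributed as $(\sigma^2+d^\top\Sigma d)\chi^2_{m_2}/m_2$ with $d=d_{T_2-1}$, so it is consistent. The error $w^{(t)}-\Sigma^{-1}a$ obeys the recursion of Step 2 with $\xi_t=-(\widehat\Sigma_t-\Sigma)w^{(t-1)}$. It therefore satisfies \eqref{eq:rec1}, and $\E\|w^{(T_2)}-\Sigma^{-1}a\|^2\to0$. The two limits follow.

\textbf{Step 4: rounding.}
With probability $1-o(1)$, all data entries are at most $p$ in absolute value and every $I-\eta\widehat\Sigma_t$ has norm at most one. On $\mathcal E_1$ the maps $R\Pi_k$ have norm at most $1/2$. Let $\mathcal E$ be the intersection of these events. Since $N\le p^2$, on $\mathcal E$ all stored numbers are at most $p^C$, and a perturbation of a stored number is amplified by at most $p^C$. Rounding to multiples of $p^{-C'}$ after each observation thus changes the outputs by at most $1/N$ for a large constant $C'$. The algorithm stores $O(rp\log p)$ numbers of $O(\log p)$ bits each.
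\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sgd}]
Run \eqref{eq:sgd} from zero for $k=\lceil c\log p/\log(2+\rho_0)\rceil$ steps with $m=\lfloor N/k\rfloor$. For small $c$ we have $k\le\log p$, and so $p/m\le2\rho_0\le2\log p$. By \eqref{eq:rec1}, for $t\le k$,
\[
1+\E\|d_t\|^2\le C(1+C\rho_0)^k\le Cp^{1/4},
\]
provided $c$ is small enough. Then \eqref{eq:rec2} gives $\E(e_1^\top d_k)^2\le C\varrho^{2k}+Cp^{-1/2}$, and Chebyshev's inequality yields the interval. By (F1), with probability $1-o(1)$ each step amplifies errors by at most $C(1+\rho_0)$, and the $k$th power of this is at most $p^C$. So $O(p)$ numbers of $O(\log p)$ bits suffice, as above.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:threshold} and \ref{cor:prop}]
Comparing $\beta^0=0$ with $\beta^0=cN^{-1/2}e_1$ shows that $\ell^*\ge cN^{-1/2}$ for every $B$. For Corollary~\ref{cor:threshold}(i), apply Theorem~\ref{thm:upper} with $r=\lfloor B/(Cp\log^2p)\rfloor$. In the stated range of $B$ we have $r\ge1$ and $4p/r\le(p^2/B)^2$. Part (ii) follows from Theorem~\ref{thm:lower}. Part (iii) follows from Theorems~\ref{thm:lower} and~\ref{thm:sgd}, since $\rho_0\le\rho/\gamma$.

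In Corollary~\ref{cor:prop} we may assume $B\ge p$, because $\ell^*$ is nonincreasing in $B$. In the first statement $\rho\to\infty$, and in the first case of the display $\rho\asymp\rho_0\asymp\log p$. The last case is attained by least squares, computed from $\sum_ix_ix_i^\top$ and $\sum_ix_iy_i$ with $O(\log p)$ bits per entry. By (F1), the smallest eigenvalue of $N^{-1}\sum_ix_ix_i^\top$ is bounded below with probability $1-o(1)$ when $N\ge2p$.
\end{proof}

It remains to prove the four lemmas. We use one more identity. For tensors with the same indices, let $\langle A,A'\rangle$ be their full contraction without conjugation. If $A$ and $A'$ have $2j$ indices and are invariant under all permutations of them, then
\begin{equation}\label{eq:wick}
\E\,\langle A,S_t^{\otimes j}\rangle\overline{\langle A',S_t^{\otimes j}\rangle}=2^jj!\,[m]_j\,\langle A,\overline{A'}\rangle .
\end{equation}
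Indeed, the complex Wick formula expresses the left side as a sum over bijections $\pi$ between the $2j$ entries of $Z_t$ and the $2j$ conjugated entries. The column indices contribute $\langle A,\overline{A'}\rangle$. The row indices contribute $m^{\cyc(\fm_0,\pi\fm_0)}$, where $\fm_0$ pairs the two legs of each box. Each matching equals $\pi\fm_0$ for $2^jj!$ bijections, and (F4) gives \eqref{eq:wick}. For several independent blocks, and tensors that are symmetric in the legs of each time, the factors in \eqref{eq:wick} multiply.

\begin{proof}[Proof of Lemma \ref{lem:replica}]
Both $Z$ and $\widetilde Z$ have the null law. By (F1), all the $Z_t$ and $\widetilde Z_t$ have norm at most $8\sqrt p$, except with probability $4se^{-4.5p}\le e^{-p}/2$. Let $\Psi$ truncate the singular values of a matrix at $8\sqrt p$. As the projection onto a convex set, $\Psi$ is $1$-Lipschitz in the Frobenius norm. It also commutes with multiplication by $e^{\mathrm i\phi}$.

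For a word $W$ of length $q$, let $f_W$ be its trace after $\Psi$ has been applied to every $Z_t$ and $\widetilde Z_t$. This is the trace of a product of $2q$ factors, and its Lipschitz constant is at most
\[
2q\sqrt p\,(8\sqrt p)^{2q-1}=q(64p)^q/4 .
\]
Let $P^\otimes$ be the law under which $Z$ and $\widetilde Z$ are independent. Multiplying one matrix that occurs in $W$ by $e^{\mathrm i\phi}$ preserves $P^\otimes$ and multiplies $f_W$ by a nonzero power of $e^{\mathrm i\phi}$. So $f_W$ has mean zero under $P^\otimes$. Applying (F1) to its real and imaginary parts gives
\[
P^\otimes\{|f_W|>q^2\sqrt B(64p)^q\}\le4e^{-8q^2B}.
\]
There are $(2s)^q\le e^{qB}$ words of length $q$. The union $E$ of these events over all words therefore has $P^\otimes(E)\le5e^{-7B}$.

Let $\mathcal A$ range over the level sets of $M$ with positive probability. Since $P^\otimes(E\cap\mathcal A^2)\le P(\mathcal A)^2$, the actual joint law satisfies
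\[
P(E)=\sum_{\mathcal A}\frac{P^\otimes(E\cap\mathcal A^2)}{P(\mathcal A)}
\le\sum_{\mathcal A}P^\otimes(E\cap\mathcal A^2)^{1/2}\le\{2^BP^\otimes(E)\}^{1/2}\le e^{-p}/2 .
\]
The lemma follows because $q^2\le4^q$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:block}]
Drop the index $t$ and apply Lemma~\ref{lem:replica} to this one block. The quantity to be bounded equals $\E(UU^\dagger)$, where $U=(u^\top Su)^j/j!$ and $U^\dagger=(u^\top S^\dagger u)^j/j!$. By (F3), the average of $UU^\dagger$ over $u$ is $\omega_{2j}$ times the coefficient of $z_1^jz_2^j$ in
\[
\E_Ge^{G^\top(z_1S+z_2S^\dagger)G/p}=\exp\Big\{\sum_{q\ge1}\frac{(2/p)^q}{2q}\tr(z_1S+z_2S^\dagger)^q\Big\}.
\]
On $\mathcal G$, this series is dominated coefficientwise by $\{1-512(z_1+z_2)\}^{-\sqrt B/2}$. Setting $z_1=z_2=2^{-11}$ bounds the coefficient by $2^{\sqrt B/2}2^{22j}$.

By \eqref{eq:wick}, $\|U\|_2^2=2^j[m]_j/j!$. This is at most $8^j2^{m/2}$, since $\sum_j4^{-j}[m]_j/j!=2^{m/2}$. By H\"older's inequality and (F2) for fixed $u$, the event $\mathcal G^c$ contributes at most
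\[
e^{-p/2}\|U\|_4^2\le e^{-p/2}72^j2^{m/2}\le72^j .
\]
Adding the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:offline}]
Let $\zeta\in\mathbb R^T$ be a centered Gaussian vector with $\E\zeta_t\zeta_{t'}=2^{-|t-t'|}$. Its covariance has norm at most $3$. Write $\bc(\fm)$ for the crossing vector of $\fm$. By Wick's formula,
\[
\sum_\fm2^{-|\bc(\fm)|}=\E\prod_t\zeta_t^{2j_t}\le\bj!\,8^J\,\E e^{\|\zeta\|^2/8}\le\bj!\,8^J2^T .
\]
This proves the count.

Let $\mathcal M$ be the set of matchings with crossing vector $\bc$. Let $A$ be the sum over $\fm\in\mathcal M$ of the tensors that place an identity matrix on each pair of $\fm$. Then $Q_{\bj,\bc}=(p^J\bj!)^{-1}\langle A,\bigotimes_tS_t^{\otimes j_t}\rangle$. The set $\mathcal M$ is invariant under permutations of the legs of any one time, and hence so is $A$. By (F4),
\[
\langle A,A\rangle=\sum_{\fm,\fm'\in\mathcal M}p^{\cyc(\fm,\fm')}\le|\mathcal M|(3p)^J .
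\]
Now \eqref{eq:wick} gives $\|Q_{\bj,\bc}\|_2^2\le(p^J\bj!)^{-2}\,\bj!\,(6m)^J|\mathcal M|(3p)^J$, and the count finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cut}]
Call the times up to $s$ \emph{past} and the others \emph{future}. The number of past legs is even, so $c_s=2d$ for an integer $d$. The case $d=0$ follows from Lemma~\ref{lem:offline}, so assume $d\ge1$.

\textbf{Step 1: cycles within the past.}
Separate from each matching the cycles that contain only past boxes. The normalization by $\bj!$ absorbs the choice of these boxes, and we obtain
\[
Q_{\bj,\bc}=\sum Q_{\bj',\bc'}\,Q^\circ_{\bj'',\bc''}.
\]
The sum is over $\bj'+\bj''=\bj$ and $\bc'+\bc''=\bc$, with $\bj'$ supported on the past. Here $Q^\circ$ is defined like $Q$, but only over the set $\mathcal M^\circ$ of matchings in which every cycle contains a future box. There are at most $2^{J+|\bc|}$ terms, so it suffices to bound one nonzero term $Q'Q^\circ$. For such a term $c_s''=2d$.

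Distinct monomials in the entries of the $Z_t$ are orthogonal. The coefficients of $Q^\circ$ are nonnegative and at most those of $Q_{\bj'',\bc''}$. Hence Lemma~\ref{lem:offline} and (F2) give
\begin{equation}\label{eq:eight}
\|Q'\|_8,\ \|Q^\circ\|_8\le C^{T+J+|\bc|}.
\end{equation}

\textbf{Step 2: two copies of the past.}
Let $Z$ and $Z_+$ denote the past and future blocks, and apply Lemma~\ref{lem:replica} with $M=M_s$. The output $F$ is a function of $(M_s,Z_+)$, and $Z_+$ is independent of $(Z,\widetilde Z)$. Therefore
\begin{equation}\label{eq:two}
|\E(FQ'Q^\circ)|^2\le\E\big|\E(Q'Q^\circ\mid M_s,Z_+)\big|^2
=\E\big\{Q'(Z)\overline{Q'(\widetilde Z)}\,\mathcal K(Z,\widetilde Z)\big\},
\end{equation}
where $\mathcal K(Z,\widetilde Z)=\E_{Z_+}\{Q^\circ(Z,Z_+)\overline{Q^\circ(\widetilde Z,Z_+)}\}$.

By \eqref{eq:eight} and H\"older's inequality, $\mathcal G^c$ contributes at most $C^{T+J+|\bc|}e^{-p/2}$ to \eqref{eq:two}. Since $d\le J\le\delta p$, we have $\delta^d\ge\delta^{\delta p}\ge e^{-p/2}$. It is thus enough to show that
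\begin{equation}\label{eq:kernel}
|\mathcal K|\le C^{T+J+|\bc|}\delta^d\quad\text{on }\mathcal G .
\end{equation}

\textbf{Step 3: the kernel.}
Let $\bj_-$ and $\bj_+$ be the past and future parts of $\bj''$, with sums $J_-$ and $J_+$. A matching $\fm\in\mathcal M^\circ$ induces a matching $\fn$ of the future legs. Two of these legs are paired in $\fn$ if they are paired in $\fm$ or are joined by a path through past boxes. Exactly $d$ of the $J_+$ pairs of $\fn$ are of the second kind, and we call them \emph{marked}. Let $A_\fm(Z)$ be the tensor on the future legs that has an identity matrix on each unmarked pair and, on each marked pair, the product of the matrices $S_t$ along its path.

The set $\mathcal M^\circ$ is invariant under permutations of the legs of any one future time. So \eqref{eq:wick} applies to $\sum_\fm A_\fm$ and gives
\begin{equation}\label{eq:K}
|\mathcal K|\le\frac{(6m)^{J_+}\bj_+!}{(p^{J_-+J_+}\bj''!)^2}\sum_{\fm,\widetilde\fm\in\mathcal M^\circ}\big|\langle A_\fm(Z),\overline{A_{\widetilde\fm}(\widetilde Z)}\rangle\big| .
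\end{equation}
Each contraction is a product of traces, one for each cycle of $\fn\cup\widetilde\fn$. The traces are of words in the matrices $S_t$ and $S_t^\dagger$, of total length $2J_-$. An empty word contributes $p$. On $\mathcal G$, a word of length $q\ge1$ contributes at most $\delta p\,(256p)^q$ in absolute value. A cycle with an empty word contains an unmarked pair of $\fn$, so there are at most $J_+-d$ such cycles. Hence
\begin{equation}\label{eq:contr}
\big|\langle A_\fm(Z),\overline{A_{\widetilde\fm}(\widetilde Z)}\rangle\big|\le(256p)^{2J_-}\delta^{d-J_+}(\delta p)^{\cyc(\fn,\widetilde\fn)} .
\end{equation}

Next we count the $\widetilde\fm\in\mathcal M^\circ$ that induce a given $\widetilde\fn$. There are at most $2^{J_+}$ choices of the marked pairs. Order and orient these pairs by a fixed rule, and concatenate their paths. There are at most $2^{J_-}$ choices of the path lengths.

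Let $t_1,\dots,t_{J_-}$ be the times of the boxes in the concatenation, and put $t_0=s+1$. A pair that joins a box of past time $t$ to a future leg contributes at least $s+1-t$ to $|\bc''|$. The triangle inequality at the junctions of the paths then gives $\sum_i|t_i-t_{i-1}|\le|\bc|$. Since $\sum_{z\in\mathbb Z}2^{-|z|}=3$, there are at most $2^{|\bc|}3^{J_-}$ such sequences of times.

Finally, there are $\bj_-!$ ways to place the labelled boxes and $2^{J_-}$ ways to orient them. These data determine $\widetilde\fm$, so the count is at most $12^J2^{|\bc|}\bj_-!$.

By (F4), $\sum_{\widetilde\fn}(\delta p)^{\cyc(\fn,\widetilde\fn)}=[\delta p]_{J_+}\le(3\delta p)^{J_+}$. By Lemma~\ref{lem:offline}, $|\mathcal M^\circ|\le\bj''!\,8^J2^{T+|\bc|}$. Inserting these bounds and \eqref{eq:contr} into \eqref{eq:K}, and using $\bj''!=\bj_-!\,\bj_+!$, we find
\[
|\mathcal K|\le C^{T+J+|\bc|}\,\frac{m^{J_+}\,p^{2J_-}\,\delta^{d-J_+}(\delta p)^{J_+}}{p^{2J_-+2J_+}}
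=C^{T+J+|\bc|}(m/p)^{J_+}\delta^d .
\]
This proves \eqref{eq:kernel}. Taking square roots in \eqref{eq:two} gives the factor $\delta^{d/2}=\delta^{c_s/4}$.
\end{proof}

\end{document}
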